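\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}
\usepackage{mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\dif}{\,\mathrm{d}}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Maximal theorems in nonpositive curvature]{Hardy--Littlewood maximal theorems for groups and manifolds of nonpositive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This article establishes the weak type $(1,1)$ inequality for the centered
Hardy--Littlewood maximal function on all right-angled Artin groups and Coxeter
groups with their standard generators, and on all braid groups with their Garside
generators. For these families, Fujiwara and Nevo had obtained inequalities of weak
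type $L(\log L)^c$. We also prove weak type $(1,1)$ on relatively hyperbolic groups,
on mapping class groups with the Teichm\"uller metric, and on the universal cover of
every closed manifold of nonpositive curvature. The last result extends
Str\"omberg's theorem on symmetric spaces.
\end{abstract}

\maketitle

\section{Introduction}
This article is concerned with the endpoint behaviour of the Hardy--Littlewood
maximal function on spaces of exponential growth that contain flats. We first recall
the doubling case and then the known results for exponential growth.
Let $X$ be a space with a metric (or pseudometric) and a measure $\mu$, and write
$B(x,r)$ for its closed balls. The \emph{centered maximal function} of $f$ is
\[
	Mf(x)=\sup_{r>0}\frac{1}{\mu(B(x,r))}\int_{B(x,r)}|f|\dif\mu .
\]
It is of \emph{weak type $(1,1)$} if there is a constant $C$ with
\begin{equation}\label{eq:weak}
	\mu(\{Mf>t\})\leq \frac Ct\|f\|_{L^1(\mu)},\qquad t>0,\ f\in L^1(\mu).
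\end{equation}
Discrete groups always carry counting measure.

If $\mu$ is doubling, as on $\mathbb R^n$ or on a group of polynomial growth,
\eqref{eq:weak} follows from Vitali's covering lemma. That argument fails when the
volume of balls grows exponentially. Nevertheless, \eqref{eq:weak} is known for the
following spaces.
\begin{enumerate}[(i)]
	\item Symmetric spaces of noncompact type
	(J.-O.~Str\"omberg \cite{Stromberg}).
	\item Homogeneous trees and free groups (R.~Rochberg and M.~Taibleson
	\cite{RT}, A.~Naor and T.~Tao \cite{NT}).
	\item Word hyperbolic groups (K.~Fujiwara and A.~Nevo \cite{FN}).
\end{enumerate}
The article \cite{FN} is the closest predecessor of the present one. It also treats
groups that are not hyperbolic, among them right-angled Artin groups, Coxeter groups
and braid groups with natural word metrics. For those it obtains an inequality of weak
type $L(\log L)^c$, and leaves open whether the logarithm is needed. We show that
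these families satisfy \eqref{eq:weak}.

\begin{thm}\label{thm:groups}
The maximal function $M$ is of weak type $(1,1)$ on
\begin{enumerate}[(a)]
	\item every finitely generated right-angled Artin group or Coxeter group, with
	the word metric of the standard generators;
	\item every braid group, with the word metric of the Garside generators;
	\item every finitely generated group that is hyperbolic relative to proper
	subgroups, with the word metric of any finite generating set;
	\item the mapping class group of a closed orientable surface of genus at least
	two, with the distance induced by an orbit in Teichm\"uller space.
\end{enumerate}
\end{thm}

The same method extends item (i) to variable curvature.

\begin{thm}\label{thm:manifolds}
Let $X$ be the universal cover of a closed Riemannian manifold of nonpositive
sectional curvature. Then $M$ is of weak type $(1,1)$ on $X$.
\end{thm}

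Both results are deduced from Theorem~\ref{thm:product}, which covers arbitrary finite
products of a large class of spaces. Products cannot be avoided, since the groups in
(a) and the manifolds in Theorem~\ref{thm:manifolds} may split. Nor can they be
handled one factor at a time. Consider $F_2\times F_2$, where $F_2$ is the free group
on two generators, and the \emph{strong} maximal function, formed with products of two
balls of independent radii. It maps the unit mass at the identity to a function of
size $3^{-|x_1|-|x_2|}$. This is at least $3^{-R}$ at about $R3^R$ points, so
the strong maximal function is not of weak type $(1,1)$.

M.~Passenbrunner \cite[Theorem~3.2]{Passenbrunner} overcame the same obstruction for
tensor product spline projections, and we adapt his idea. He replaces the strong
maximal function by an intrinsic one and covers its level set by maximal atoms. He
then sorts the contributions by the displacement between an atom and the mass it
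detects. For a fixed displacement, nestedness prevents any mass from being counted
twice, and the sum over all displacements is a geometric series.

In our setting, the atoms become orthants in a lattice $\mathbb Z^d$ with an
exponential weight, and maximal orthants form an antichain. For $\ell^\infty$
products, a fixed displacement leaves a single chain, so that again no mass is counted
twice. For $\ell^1$ and $\ell^2$ products, this is replaced by a weighted count of
antichains. To pass from $X$ to the lattice, we integrate a Poisson kernel over a
family of flats. On symmetric spaces, such a reduction goes back to Str\"omberg
\cite{Stromberg}. On groups, we use a finite version of the Patterson--Sullivan
construction and its shadow lemma \cite{Sullivan}, based on results of W.~Yang
\cite{Yang}.

The article is arranged as follows. Section~\ref{sec:prelim} lists the geometric facts
that we quote. Section~\ref{sec:lattice} contains the maximal inequalities on weighted
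lattices. In Section~\ref{sec:product} we transfer them to product spaces, and in
Section~\ref{sec:final} we deduce Theorems~\ref{thm:groups} and~\ref{thm:manifolds}.

\section{Preliminaries}\label{sec:prelim}
We write $A\lesssim B$ if $A\leq CB$ for a constant $C$ that depends only on the spaces
under consideration, and $A\simeq B$ if also $B\lesssim A$. We put
$\mathbb N=\{1,2,\ldots\}$ and $\mathbb N_0=\mathbb N\cup\{0\}$. Order relations and
integer parts of vectors are understood coordinatewise. An \emph{antichain} is a set of
pairwise incomparable vectors.

Let a discrete group $G$ act properly by isometries on a proper geodesic space $Y$
with base point $o$. We set $|g|=\dist(o,go)$ and give $G$ the pseudometric
$|x^{-1}y|$. Word metrics correspond to the case where $Y$ is a Cayley graph. An
element $g$ is \emph{contracting} if $j\mapsto g^jo$ is a quasi-isometric embedding of
$\mathbb Z$ and if, for some $C$, every geodesic at distance at least $C$ from
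$\langle g\rangle o$ has a nearest point projection to $\langle g\rangle o$ of
diameter at most $C$.

The next statement combines the Extension Lemma and Theorem~B of \cite{Yang}.

\begin{thm}[Yang]\label{thm:yang}
Suppose that $G$ is not virtually cyclic and has a contracting element.
\begin{enumerate}
	\item There are a finite set $F\subset G$ and a constant $D$ with the following
	property. For all $g,b\in G$, there is $c\in F$ such that every geodesic from
	$o$ to $gcbo$ passes within distance $D$ of $go$.
	\item If the action is cocompact or, more generally, statistically
	convex-cocompact, then there is $\delta>0$ with
	\begin{equation}\label{eq:growth}
		\#\{g\in G:|g|\leq r\}\simeq e^{\delta r},\qquad r\geq0.
	\end{equation}
\end{enumerate}
\end{thm}

\begin{defin}
The group $G$, together with its action, is of \emph{contracting type} if it is not
virtually cyclic, has a contracting element, and satisfies \eqref{eq:growth}.
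\end{defin}

By Theorem~\ref{thm:yang} and the references given below, which supply the contracting
elements, the following groups are of contracting type.
\begin{enumerate}
	\item[(E1)] Right-angled Artin groups whose defining graph has at least two
	vertices and is not a join, and irreducible Coxeter groups that are neither finite
	nor affine, acting on their standard Cayley graphs \cite{CG}.
	\item[(E2)] Braid groups on at least three strands modulo their center, acting on
	the Cayley graph of the Garside generators \cite{CW}.
	\item[(E3)] Groups that are hyperbolic relative to proper subgroups and not
	virtually cyclic, acting on any locally finite Cayley graph \cite{GP,Yang}.
	\item[(E4)] The mapping class groups in Theorem~\ref{thm:groups}, acting on
	Teichm\"uller space \cite{Minsky}. This action is statistically convex-cocompact
	\cite{Yang}.
	\item[(E5)] Groups that are not virtually cyclic and act properly and cocompactly
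	on a proper CAT(0) space with a rank one isometry \cite{BF}.
\end{enumerate}

Next, let $X$ be a symmetric space of noncompact type and rank $k$, with base point
$o$. Let $N$, $\bar N$ and $A=\exp\mathfrak a$ be the usual Iwasawa subgroups, so that
$X=NAo=\bar NAo$, and let $2\rho$ be the sum of the positive roots with multiplicities.
We give $\mathfrak a$ the Euclidean norm for which $H\mapsto\exp(H)o$ is isometric and
regard $\rho$ as a vector in $\mathfrak a$. Define $h:X\to\mathfrak a$ by
$h(n\exp(H)o)=H$ for $n\in N$. We need the following standard facts, see
\cite{Helgason,Knieper,Stromberg}.
\begin{enumerate}
	\item[(S1)] The map $h$ is $1$-Lipschitz, and $h(\exp(H)x)=H+h(x)$.
	\item[(S2)] The map $u\mapsto \exp(H)u\exp(-H)$ multiplies the Haar measure of the
	unimodular group $\bar N$ by $e^{-\langle2\rho,H\rangle}$, and
	$\int_{\bar N}e^{\langle 2\rho,h(uo)\rangle}\dif u<\infty$.
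	\item[(S3)] Balls of radius $r\geq1$ have volume
	$\simeq r^{(k-1)/2}e^{|2\rho|r}$.
\end{enumerate}

Finally, Eberlein's splitting theorem \cite{Eberlein} and the rank rigidity theorem
\cite{Ballmann,BS,EH} give the following structure result.

\begin{thm}\label{thm:structure}
The universal cover of a closed manifold of nonpositive sectional curvature is a
Riemannian product $X_1\times\cdots\times X_m\times\mathbb R^l$ with $m,l\geq0$, where
each $X_i$ either is a symmetric space of noncompact type or carries a group action as
in {\rm(E5)}.
\end{thm}

\section{Maximal functions on weighted lattices}\label{sec:lattice}
From now on, $Z$ denotes either a Euclidean space with Lebesgue measure $\sigma$, or a
finitely generated group of polynomial growth with a word metric and counting measure
$\sigma$. It may be a single point. We write $Q(z,\ell)$ for the closed balls of $Z$
and $|Q_\ell|$ for their measure. In both cases there is $\kappa\geq0$ with
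\begin{equation}\label{eq:doubling}
	|Q_{\lambda\ell}|\lesssim\lambda^\kappa|Q_\ell|,\qquad \lambda,\ell\geq1.
\end{equation}
Fix $d\geq1$ and $\delta\in(0,\infty)^d$, and define a measure $\omega$ on
$\mathbb Z^d\times Z$ by
\[
	\int\varphi\dif\omega=\sum_{u\in\mathbb Z^d}e^{\langle\delta,u\rangle}
	\int_Z\varphi(u,z)\dif\sigma(z).
\]
Let $p\in\{1,2,\infty\}$, let $p'$ be the conjugate exponent, and set
$\eta=\|\delta\|_{p'}$. Denote by $a$ the number of indices $i$ at which $\delta_i$ is
maximal, and put
\begin{equation}\label{eq:V}
	V(r)=r^\alpha e^{\eta r}|Q_{r^{1-1/p}}|,\qquad
	\alpha=\begin{cases}a-1,&p=1,\\ (d-1)/2,&p=2,\\ 0,&p=\infty.\end{cases}
\end{equation}
The model for the Hardy--Littlewood maximal function will be
\[
	\mathscr N\varphi(u,z)=\sup_{r\in\mathbb N}\frac1{V(r)}\sum_{n\in\mathbb Z^d}
	\int_{\{\zeta\,:\,\|(n,\dist(z,\zeta))\|_p\leq r\}}
	|\varphi(u-n,\zeta)|\dif\sigma(\zeta).
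\]

\begin{prop}\label{prop:model}
For all $\varphi\in L^1(\omega)$ and $t>0$,
\[
	\omega(\{\mathscr N\varphi>t\})\lesssim \frac1t\|\varphi\|_{L^1(\omega)}.
\]
\end{prop}

We derive this from a covering theorem. For
$w:\mathbb Z^d\times\mathbb N\to[0,\infty)$, set
\[
	\|w\|_*=\sup\Big\{\sum_{(n,r)\in A}w(n,r):
	A\subset\mathbb Z^d\times\mathbb N\text{ is an antichain}\Big\}.
\]
Given also a nondecreasing function $\ell:\mathbb N\to[1,\infty)$, let
\[
	b(u,r,z)=\sum_{v\in\mathbb Z^d}w(u-v,r)\,
	\frac{e^{\langle\delta,v-u\rangle}}{|Q_{\ell(r)}|}
	\int_{Q(z,\ell(r))}|\varphi(v,\zeta)|\dif\sigma(\zeta)
\]
and $\mathscr M_{w,\ell}\varphi(u,z)=\sup_{r\in\mathbb N}b(u,r,z)$.

\begin{thm}\label{thm:covering}
There is a constant $C$, depending only on $\delta$ and $Z$, such that
\[
	\omega(\{\mathscr M_{w,\ell}\varphi>t\})\leq
	\frac{C\|w\|_*}{t}\|\varphi\|_{L^1(\omega)},\qquad t>0.
\]
\end{thm}
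\begin{proof}
Let $\Lambda\subset\mathbb Z^d\times\mathbb N$ be finite. It suffices to estimate the
measure of
\[
	E=\{(u,z):b(u,r,z)>t\text{ for some $r$ with }(u,r)\in\Lambda\}
\]
independently of $\Lambda$. We run through $\Lambda$ in order of nonincreasing
coordinate sum, so that each element comes after all larger ones. At the step $(u,r)$,
we choose a maximal set $\Gamma_{u,r}\subset\{z:b(u,r,z)>t\}$ subject to the following
condition: the balls $Q(z,\ell(r))$, $z\in\Gamma_{u,r}$, are disjoint from each other
and from all balls chosen at steps $(u',r')$ that are strictly larger than $(u,r)$ in
the coordinatewise order. The sets $\Gamma_{u,r}$ are countable, since balls have
positive measure.

Suppose that $(u',r')\in\Lambda$ and $b(u',r',z')>t$. By maximality, $Q(z',\ell(r'))$
meets a ball $Q(z,\ell(r))$ with $z\in\Gamma_{u,r}$ and $(u,r)\geq(u',r')$. As $\ell$
is nondecreasing, $(u',z')$ belongs to
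\[
	\{v\in\mathbb Z^d:v\leq u\}\times Q(z,2\ell(r)).
\]
The $\omega$-measure of this set equals
$\prod_i(1-e^{-\delta_i})^{-1}e^{\langle\delta,u\rangle}|Q_{2\ell(r)}|$. Hence, by
\eqref{eq:doubling},
\begin{equation}\label{eq:cover}
	\omega(E)\leq C\sum_{(u,r)\in\Lambda}\sum_{z\in\Gamma_{u,r}}
	e^{\langle\delta,u\rangle}|Q_{\ell(r)}|.
\end{equation}

For $\zeta\in Z$, let $A(\zeta)$ be the set of all $(u,r)\in\Lambda$ such that $\zeta$
lies in a ball chosen at the step $(u,r)$. By construction, this ball is unique and
$A(\zeta)$ is an antichain. We multiply each term in \eqref{eq:cover} by
$b(u,r,z)/t>1$ and change the order of summation to obtain
\[
	\omega(E)\leq\frac Ct\sum_{v\in\mathbb Z^d}e^{\langle\delta,v\rangle}
	\int_Z|\varphi(v,\zeta)|\sum_{(u,r)\in A(\zeta)}w(u-v,r)\dif\sigma(\zeta).
\]
Translates of antichains are antichains, so the inner sum is at most $\|w\|_*$.
\end{proof}

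For $p=1$ we also need the following form of Lubell's inequality \cite{Lubell}.

\begin{lem}\label{lem:lubell}
Every antichain $A\subset\mathbb N_0^a$ satisfies
$\sum_{j\in A}(1+\|j\|_1)^{1-a}\leq1$.
\end{lem}
\begin{proof}
Consider P\'olya's urn, the random path that starts at $0$ and moves from $j$ to
$j+e_i$ with probability $(j_i+1)/(\|j\|_1+a)$. After $q$ steps it is uniformly
distributed on $\{\|j\|_1=q\}$, a set with at most $(1+q)^{a-1}$ elements. Thus it
visits $j$ with probability at least $(1+\|j\|_1)^{1-a}$. Being increasing, it visits
$A$ at most once.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:model}]
If $\|n\|_p\leq r$, then $\eta r-\langle\delta,n\rangle\geq0$ by H\"older's
inequality. This quantity measures the displacement of $n$ from the heaviest part of
the ball. For $s\in\mathbb N_0$, set
\[
	D_s=\{(n,r)\in\mathbb Z^d\times\mathbb N:\|n\|_p\leq r,\
	s\leq\eta r-\langle\delta,n\rangle<s+1\}
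\]
and $w_s(n,r)=r^{-\alpha}\mathbf 1_{D_s}(n,r)$. We claim that
\begin{equation}\label{eq:claim1}
	\|w_s\|_*\lesssim(s+1)^{d+1}
\end{equation}
and that, for some constant $C_0\geq1$ and all $\lambda\geq0$,
\begin{equation}\label{eq:claim2}
	(n,r)\in D_s,\ \|(n,\lambda)\|_p\leq r\quad\Longrightarrow\quad
	\lambda\leq\ell_s(r):=C_0(s+1)r^{1-1/p}.
\end{equation}

Assume this for the moment. On $D_s$ we have
$e^{-\eta r}\leq e^{-s}e^{-\langle\delta,n\rangle}$. Therefore \eqref{eq:claim2} and
\eqref{eq:doubling} give
\[
	\mathscr N\varphi\lesssim\sum_{s\geq0}e^{-s}(s+1)^\kappa
	\mathscr M_{w_s,\ell_s}\varphi.
\]
For a sufficiently small constant $c>0$, the set $\{\mathscr N\varphi>t\}$ is thus
contained in the union of the sets $\{\mathscr M_{w_s,\ell_s}\varphi>cte^{s/2}\}$.
Theorem~\ref{thm:covering} and \eqref{eq:claim1} then yield
\[
	\omega(\{\mathscr N\varphi>t\})\lesssim\frac1t\sum_{s\geq0}e^{-s/2}(s+1)^{d+1}
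	\|\varphi\|_{L^1(\omega)},
\]
as required. It remains to verify \eqref{eq:claim1} and \eqref{eq:claim2}. Let
$A\subset D_s$ be a nonempty finite antichain.

\medskip
\textsc{Case 1:} $p=\infty$. Here \eqref{eq:claim2} is clear. On $D_s$, the integers
$r-n_i$ are nonnegative and $\sum_i\delta_i(r-n_i)<s+1$. So the vector $(r-n_i)_i$
takes $\lesssim(s+1)^d$ values. The pairs $(n,r)$ with a fixed value form a chain,
which contains at most one element of $A$. This proves \eqref{eq:claim1}.

\medskip
\textsc{Case 2:} $p=1$. We may assume that $\delta_i=\eta$ exactly for $i\leq a$. In
the identity
\[
	\eta r-\langle\delta,n\rangle=\eta(r-\|n\|_1)+\sum_{i=1}^d(\eta|n_i|-\delta_in_i),
\]
all terms on the right are nonnegative on $D_s$. Hence the integers
\[
	r-\|n\|_1,\qquad n_i^-\ (i\leq a),\qquad n_i\ (i>a)
\]
have absolute value $\lesssim s+1$, where $n_i^\pm=\max(\pm n_i,0)$. The first of these
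bounds gives \eqref{eq:claim2}. Now fix all of these integers, for which there are
$\lesssim(s+1)^{d+1}$ possibilities. Then $(n,r)$ is a nondecreasing function of
$j=(n_1^+,\ldots,n_a^+)$. The corresponding elements of $A$ therefore have distinct
vectors $j$, and these form an antichain. Since $r\geq(1+\|j\|_1)/2$,
Lemma~\ref{lem:lubell} bounds the sum of $r^{1-a}$ over these elements by $2^{a-1}$.
This proves \eqref{eq:claim1}.

\medskip
\textsc{Case 3:} $p=2$. Let $\theta=\delta/\eta$, and write
$n=\langle\theta,n\rangle\theta+n^\perp$. If $(n,r)\in D_s$ and
$\|(n,\lambda)\|_2\leq r$, then
\begin{equation}\label{eq:cap}
	|n^\perp|^2+\lambda^2\leq(r-\langle\theta,n\rangle)(r+\langle\theta,n\rangle)
	\leq2r(s+1)/\eta,
\end{equation}
which gives \eqref{eq:claim2}. Let $(n,r)$ and $(\tilde n,\tilde r)$ be distinct
elements of $A$ with $r\leq\tilde r$. Since they are incomparable, $\tilde n_i<n_i$ for
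some $i$, and so
\[
	\theta_i\langle\theta,\tilde n-n\rangle\leq|\tilde n^\perp-n^\perp|.
\]
By the definition of $D_s$, the number $\langle\theta,\tilde n-n\rangle$ differs from
$\tilde r-r$ by at most $1/\eta$. As all coordinates of $\theta$ are positive, we
conclude that
\begin{equation}\label{eq:graph}
	|\tilde r-r|+|\tilde n-n|\lesssim1+|\tilde n^\perp-n^\perp|.
\end{equation}

Let $R$ be the largest value of $r$ occurring in $A$, and set $L=\sqrt{R(s+1)}$. By
\eqref{eq:cap}, we have $|n^\perp|\lesssim L$ on $A$. By \eqref{eq:graph}, only a bounded
number of elements of $A$ have $n^\perp$ in a given unit ball of the hyperplane
$\theta^\perp$. Consequently, $\#A\lesssim L^{d-1}$. Moreover, \eqref{eq:graph} shows that
$R-r\lesssim L$ on $A$. So either $r\geq R/2$ throughout $A$, or $R\lesssim s+1$. In the
first case, the sum of $w_s$ over $A$ is $\lesssim(s+1)^{(d-1)/2}$. In the second case,
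it is at most $\#A\lesssim(s+1)^{d-1}$. This proves \eqref{eq:claim1}.
\end{proof}

\section{The maximal theorem for products}\label{sec:product}
In this section, a \emph{space} is either a countable set with a pseudometric and
counting measure, or a complete Riemannian manifold with its volume. The following
definition isolates what is needed to transfer Proposition~\ref{prop:model}. One may
think of $\xi$ as a boundary point, of $h_\xi$ as its Busemann function, and of
$\{x:(\xi,x)\in S\}$ as a neighbourhood of a ray or a flat that points to~$\xi$.

\begin{defin}\label{def:admissible}
A space $(X,\mu)$ is \emph{admissible} of rank $k\geq1$ and exponent
$\delta\in(0,\infty)^k$ if
\begin{enumerate}
	\item[(A0)] $\mu(B(x,r))\simeq r^{(k-1)/2}e^{|\delta|r}$ for $x\in X$ and $r\geq1$,
\end{enumerate}
and if for every ball $K\subset X$ there are a $\sigma$-finite measure space
$(\Omega,\nu)$, a measurable map $(\xi,x)\mapsto h_\xi(x)$ from $\Omega\times K$ to
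$\mathbb R^k$, and a measurable set $S\subset\Omega\times K$ such that
\begin{enumerate}
	\item[(A1)] $|h_\xi(x)-h_\xi(y)|\leq\dist(x,y)$ for $\xi\in\Omega$ and $x,y\in K$,
	\item[(A2)] $\int_\Omega e^{\langle\delta,h_\xi(x)\rangle}\dif\nu(\xi)\lesssim1$
	for $x\in K$,
	\item[(A3)] $\int_\Omega\mathbf 1_S(\xi,x)e^{\langle\delta,h_\xi(x)\rangle}
	\dif\nu(\xi)\gtrsim1$ for $x\in K$,
	\item[(A4)] $\mu(\{x:(\xi,x)\in S,\ \lfloor h_\xi(x)\rfloor=u\})\lesssim1$ for
	$\xi\in\Omega$ and $u\in\mathbb Z^k$.
\end{enumerate}
Here $|\cdot|$ is the Euclidean norm, and the constants must not depend on $K$.
\end{defin}

\begin{thm}\label{thm:product}
Let $X_1,\ldots,X_m$ be admissible spaces, where $m\geq1$, and let $Z$ be as in
Section~\ref{sec:lattice}. Let $p\in\{1,2,\infty\}$, and if $p\neq2$, assume that all
$X_i$ have rank one. Equip $X_1\times\cdots\times X_m\times Z$ with the product measure
and with the $\ell^p$ norm of the distances in the $m+1$ factors.

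Then, for some $r_0$, the centered maximal function $M_{r_0}$ formed with the radii
$r\geq r_0$ is of weak type $(1,1)$.
\end{thm}
\begin{proof}
Let $X_i$ have rank $k_i$ and exponent $\delta^i$. Set $d=k_1+\cdots+k_m$ and
$\delta=(\delta^1,\ldots,\delta^m)$, and use the notation of Section~\ref{sec:lattice}
for this vector $\delta$. Let $\mu$ be the product measure on
$X=X_1\times\cdots\times X_m$.

\medskip
\textsc{Part I:} The volume of balls.\\
We show that, for sufficiently large $r_0\geq1$,
\begin{equation}\label{eq:volume}
	(\mu\otimes\sigma)\big(B((x,z),r)\big)\gtrsim V(r),\qquad r\geq r_0.
\end{equation}
For $p=\infty$ this is immediate from (A0). For the other values of $p$, observe that by
(A0) there is $\tau\geq1$ such that the sets
\[
	T(v)=\{y\in X:v_i-\tau<\dist(x_i,y_i)\leq v_i\text{ for all }i\},
	\qquad v\in[\tau+1,\infty)^m,
\]
satisfy
\[
	\mu(T(v))\gtrsim\prod_{i=1}^m v_i^{(k_i-1)/2}e^{|\delta^i|v_i}.
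\]
They are disjoint for vectors $v$ that are $\tau$-separated in the maximum norm.

If $p=1$, we use vectors with $\sum_iv_i=r-1$ and with $v_i=\tau+1$ whenever
$\delta^i<\eta$. For large $r$, we can choose $\gtrsim r^{a-1}$ of them that are
$\tau$-separated. Each set $T(v)\times Q(z,1)$ lies in the ball and has measure
$\gtrsim e^{\eta r}$. This gives \eqref{eq:volume}.

If $p=2$, consider the unit vector $\vartheta=(|\delta^i|/\eta)_{i=1}^m$ and the vectors
$v=(r-1)\vartheta+v'$ with $v'\perp\vartheta$ and $|v'|\leq\sqrt r/2$. For large $r$,
their coordinates are $\simeq r$, they satisfy $|v|^2+r\leq r^2$, and we can choose
$\gtrsim r^{(m-1)/2}$ of them that are $\tau$-separated. Each set
$T(v)\times Q(z,\sqrt r)$ lies in the ball and has measure
$\gtrsim r^{(d-m)/2}e^{\eta r}|Q_{\sqrt r}|$. Again \eqref{eq:volume} follows.

\medskip
\textsc{Part II:} Comparison with the lattice.\\
Let $K$ be a product of balls $K_i\subset X_i$. By monotone convergence, it suffices to
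consider integrable functions $f\geq0$ that vanish outside $K\times Z$, and to estimate
the measure of
\[
	E=\{(x,z)\in K\times Z:M_{r_0}f(x,z)>t\}
\]
with a constant independent of $K$. Take the products of the objects that
Definition~\ref{def:admissible} provides for the balls $K_i$. This gives
$(\Omega,\nu)$, maps $h_\xi:K\to\mathbb R^d$ and a set $S\subset\Omega\times K$ that
satisfy (A2)--(A4). For $\xi\in\Omega$, define a function on $\mathbb Z^d\times Z$ by
\[
	\varphi_\xi(v,\zeta)=\int_{\{y\in K\,:\,\lfloor h_\xi(y)\rfloor=v\}}
	f(y,\zeta)\dif\mu(y).
\]
By (A2) and Fubini's theorem,
\begin{equation}\label{eq:mass}
	\int_\Omega\|\varphi_\xi\|_{L^1(\omega)}\dif\nu(\xi)\lesssim\|f\|_{L^1}.
\end{equation}

Suppose that the points $(x,z)$ and $(y,\zeta)$ of $K\times Z$ have distance at most $r$.
Apply (A1) in each factor, recalling that all ranks equal one unless $p=2$. For
$n=\lfloor h_\xi(x)\rfloor-\lfloor h_\xi(y)\rfloor$, this gives
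\[
	\|(n,\dist(z,\zeta))\|_p\leq\lceil r\rceil+d.
\]
Since $V(\lceil r\rceil+d)\lesssim V(r)$, inequality \eqref{eq:volume} now implies
\begin{equation}\label{eq:pointwise}
	M_{r_0}f(x,z)\leq C\,\mathscr N\varphi_\xi(\lfloor h_\xi(x)\rfloor,z),
	\qquad (x,z)\in K\times Z,\ \xi\in\Omega.
\end{equation}

\medskip
\textsc{Part III:} Integration over $\Omega$.\\
For fixed $\xi$, we split $E$ according to the value of $\lfloor h_\xi(x)\rfloor$. Using
\eqref{eq:pointwise}, (A4) and Proposition~\ref{prop:model}, we obtain
\begin{align*}
	\int_E\mathbf 1_S(\xi,x)e^{\langle\delta,h_\xi(x)\rangle}\dif\mu(x)\dif\sigma(z)
	&\lesssim\omega(\{\mathscr N\varphi_\xi>t/C\})\\
	&\lesssim\frac1t\|\varphi_\xi\|_{L^1(\omega)}.
\end{align*}
We integrate this with respect to $\nu$. By (A3) on the left and \eqref{eq:mass} on the
right, the result is $(\mu\otimes\sigma)(E)\lesssim\|f\|_{L^1}/t$.
\end{proof}

\begin{remark}
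The radii $r<r_0$ cause no difficulty in our applications. On a group with a
left-invariant pseudometric and finite balls, the corresponding maximal function is at
most $\sum_{y\in B(x,r_0)}|f(y)|$, which is a bounded operator on $\ell^1$. On a manifold
with cocompact isometry group, the volume is doubling for bounded radii, and Vitali's
lemma applies. In both situations, Theorem~\ref{thm:product} therefore gives
\eqref{eq:weak} for $M$ itself.
\end{remark}

\section{The maximal theorem for groups and manifolds}\label{sec:final}
We now check that the spaces of Section~\ref{sec:prelim} are admissible.

\begin{lem}\label{lem:contracting}
A group $G$ of contracting type is admissible of rank one. If the space $Y$ on which it
acts is a Riemannian manifold and the action is cocompact, then $Y$ is admissible of rank
one as well.
\end{lem}
\begin{proof}
Let $X$ be either $G$ or $Y$. In the first case, we identify $g$ with $go$ when we
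measure distances. In both cases there is $D'\geq0$ such that every point of $X$ is
within distance $D'$ of the orbit $Go$. Condition (A0) follows from \eqref{eq:growth}.
Summation by parts in \eqref{eq:growth} also gives
\begin{equation}\label{eq:poincare}
	\sum_{|g|\leq R}e^{-\delta|g|}\simeq R,\qquad R\geq1.
\end{equation}

Let $F$ and $D$ be as in Theorem~\ref{thm:yang}. Given a ball $K$, choose $R\geq1$ so
large that $|c|\leq R$ for $c\in F$ and $\dist(o,x)\leq R-D'$ for $x\in K$. Let
$\Omega=\{\xi\in G:|\xi|\leq3R\}$, and let $\nu$ be $1/R$ times counting measure. For each
$\xi\in\Omega$, fix a geodesic $\gamma_\xi$ from $o$ to $\xi o$, and set
\[
	h_\xi(x)=-\dist(x,\xi o),\qquad
	S=\{(\xi,x)\in\Omega\times K:\dist(x,\gamma_\xi)\leq D+D'\}.
\]
Condition (A1) is the triangle inequality. The points of the set in (A4) lie within
$D+D'$ of $\gamma_\xi$, and their distances from its endpoint differ by at most one. So
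this set has diameter at most $4(D+D')+1$, and (A4) follows from (A0).

Let $x\in K$, and choose $g\in G$ with $\dist(x,go)\leq D'$. Then $|g|\leq R$ and
$e^{\delta h_\xi(x)}\simeq e^{-\delta|g^{-1}\xi|}$. Since $|g^{-1}\xi|\leq4R$ on
$\Omega$, condition (A2) follows from \eqref{eq:poincare}. For every $b\in G$ with
$|b|\leq R$, Theorem~\ref{thm:yang} gives $c\in F$ such that $\xi=gcb$ satisfies
$(\xi,x)\in S$. Each $\xi$ arises from at most $\#F$ elements $b$, and
$|g^{-1}\xi|\leq|b|+\max_{c\in F}|c|$. Hence the integral in (A3) is
\[
	\gtrsim\frac1R\sum_{|b|\leq R}e^{-\delta|b|}\simeq1. \qedhere
\]
\end{proof}

\begin{lem}\label{lem:symmetric}
A symmetric space of noncompact type and rank $k$ is admissible of rank $k$.
\end{lem}
\begin{proof}
Identify $\mathfrak a$ with $\mathbb R^k$ by means of an orthonormal basis in which all
coordinates of $\delta=2\rho$ are positive. Then (A0) is (S3). Let $\Omega=\bar N$ with
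Haar measure, and set
\[
	h_\xi(x)=h(\xi^{-1}x),\qquad
	S=\{(\xi,x)\in\Omega\times K:\dist(x,\xi Ao)\leq1\}.
\]
Condition (A1) follows from (S1). If $\dist(x,\xi\exp(H)o)\leq1$, then
$|h_\xi(x)-H|\leq1$. So the set in (A4) has diameter at most $4+\sqrt k$, and (A4) holds.

Write $x=u_0\exp(H)o$ with $u_0\in\bar N$, and substitute
\[
	\xi=u_0\exp(H)u^{-1}\exp(-H),\qquad u\in\bar N.
\]
Then $\xi^{-1}x=\exp(H)uo$, and (S1) and (S2) give
\[
	e^{\langle\delta,h_\xi(x)\rangle}\dif\xi=e^{\langle\delta,h(uo)\rangle}\dif u.
\]
The measure on the right is finite and does not depend on $x$, which proves (A2). Finally,
$(\xi,x)\in S$ whenever $\dist(uo,o)\leq1$. These elements $u$ form a fixed neighbourhood
of the identity, which proves (A3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:manifolds}]
Decompose $X$ as in Theorem~\ref{thm:structure}. If $m=0$, the assertion is classical.
Otherwise, all factors $X_i$ are admissible by Lemmas~\ref{lem:contracting}
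and~\ref{lem:symmetric}. Apply Theorem~\ref{thm:product} and the remark after it, with
$p=2$ and $Z=\mathbb R^l$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:groups}]
For groups of polynomial growth the assertion is classical, so we exclude them. By
Lemma~\ref{lem:contracting}, Theorem~\ref{thm:product} and the remark after it,
\eqref{eq:weak} holds on
\begin{equation}\label{eq:productgroup}
	G_1\times\cdots\times G_m\times Z
\end{equation}
with the $\ell^1$, $\ell^2$ or $\ell^\infty$ product metric, whenever the groups $G_i$ are
of contracting type and the group $Z$ has polynomial growth. In view of (E3) and (E4),
the case of $m=1$ and trivial $Z$ gives (c) and (d).

For (a), decompose the group into its irreducible standard direct factors. The standard
word length is the sum of the word lengths in these factors. The infinite cyclic factors
of a right-angled Artin group, and the finite and affine factors of a Coxeter group,
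together form a virtually abelian group $Z$. The other factors are of contracting type by
(E1). Thus (a) is the $\ell^1$ case of \eqref{eq:productgroup}.

It remains to prove (b). Let $G$ be the braid group on $n\geq3$ strands, and let $\Delta$
be the half twist. The Garside generators are the simple braids, that is, the positive
divisors of $\Delta$, among which we count the identity. We use three standard facts. The
center of $G$ is generated by $\Delta^2$. Conjugation by $\Delta$ permutes the simple
braids. The inverses of the simple braids are exactly the elements $\Delta^{-1}s$ with
$s$ simple.

Let $B_r$ and $\bar B_r$ be the balls of radius $r\in\mathbb N_0$ about the identity in $G$
and in $\bar G=G/\langle\Delta^2\rangle$. By the facts above, every element of $\bar B_r$
has a lift $\Delta^\varepsilon s_1\cdots s_r$ with $\varepsilon\in\{0,1\}$ and simple
braids $s_i$. For $1\leq j\leq r/2$, the lift $\Delta^{\varepsilon-2j}s_1\cdots s_r$
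belongs to $B_r$, because each of its at most $r$ factors $\Delta^{-1}$ can be combined
with a different simple factor. So every element of $\bar B_r$ has at least
$\max(1,\lfloor r/2\rfloor)$ lifts in $B_r$, and
\begin{equation}\label{eq:braid}
	\#B_r\geq\frac{r+1}{4}\,\#\bar B_r.
\end{equation}

Let $e:G\to\mathbb Z$ be the exponent sum and $q=e(\Delta)>0$. The homomorphism
$\iota:G\to\bar G\times\mathbb Z$, $g\mapsto(\bar g,e(g))$, is injective, and
\[
	\iota(B_r)\subset\bar B_r\times\{-qr,\ldots,qr\}.
\]
If $\mathbb Z$ is given the generators $1,\ldots,q$, the right hand side is the ball of
radius $r$ in the $\ell^\infty$ product metric. By \eqref{eq:braid}, its cardinality is
$\lesssim\#B_r$. Given $f\in\ell^1(G)$, let $\tilde f$ be equal to $f\circ\iota^{-1}$ on
$\iota(G)$ and to zero elsewhere. Then $Mf(g)\lesssim M\tilde f(\iota(g))$ for all
$g\in G$. Since $\bar G$ is of contracting type by (E2), assertion (b) follows from the
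$\ell^\infty$ case of \eqref{eq:productgroup}.
\end{proof}

\begin{remark}
The maximal function depends on the metric and not only on its quasi-isometry class. Our
arguments do not decide \eqref{eq:weak} for arbitrary generating sets of the groups in
(a) and (b), or for word metrics on mapping class groups.
\end{remark}

\end{document}
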